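\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,braket}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\nin}{n_{\rm in}}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Quantum circuit for the fast Fourier transform\\
with fewer than $N\log N$ gates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a garbage-free quantum circuit for the Fourier transform of $N$
basis-encoded numbers (QFFT). For a fixed word length and a fixed
root-mean-square accuracy, it has $O(N(\log N)^{1/2+\eps})$ NOT, CNOT and
Toffoli gates, for any $\eps>0$. It works in place, needs only one spare qubit
per real number, and applies to all data whose spectrum does not overflow.
In the format of Asaka, Sakai and Yahagi, where $\log_2N$ extra qubits per
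number exclude overflow, the gate count drops from $O(N\log^2N)$ to
$O(N\log N)$, and we show that this is optimal. The main ingredient is a
numerically stable Fourier algorithm. It turns a saving in arithmetic
operations into a saving in bit operations, also for words much shorter than
$\log N$ bits.
\end{abstract}

\section{Introduction}

The Fourier transform enters quantum computing in two forms. The quantum
Fourier transform, used in Shor's algorithm \cite{Shor}, acts on amplitudes.
The quantum version of the fast Fourier transform (QFFT), introduced by Asaka,
Sakai and Yahagi \cite{ASY}, acts on numbers written in the computational basis:
\begin{equation}
\bigotimes_{j=0}^{N-1}\ket{x_j}\longmapsto\bigotimes_{k=0}^{N-1}\ket{X_k},
\qquad X_k=(F_Nx)_k=\frac1{\sqrt N}\sum_{j=0}^{N-1}W_N^{jk}x_j .
\label{QFFT}
\end{equation}
Here $N=2^n$ and $W_N=e^{-2\pi i/N}$. Unlike \cite{ASY}, we normalize the
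transform to be unitary. If a circuit for \eqref{QFFT} leaves no garbage, it
transforms a superposition of data sets coherently.

The circuit of \cite{ASY} implements the butterflies of the FFT \cite{CT} by
reversible adders and shifts. Its gate count is
\begin{equation}
\{32\nin-33+A(45\nin-42)\}\,\frac N2\log_2N,
\label{old}
\end{equation}
where $\nin$ is the number of qubits per real number and $2^{-A}$ is the
accuracy of each rotation. Data with $m$ digits are extended to $\nin=m+n$
digits against overflow. Hence \eqref{old} is of order $N\log^2N$ even for fixed
$m$ and $A$. Floating-point butterflies would reduce this to
$N\log N(\log\log N)^{O(1)}$.

The order $N\log N$ has recently been beaten for exact arithmetic.
Ref.~\cite{OAI1} uses $O(N(\log N)^{1-\gamma})$ complex operations with
$\gamma=10^{-13}$, and subsequent work reached $\gamma\approx0.003$
\cite{YL}; see also \cite{Depth}. The bounds of \cite{OAI1,YL} charge one unit
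for an operation of unlimited precision, and \cite{OAI1} expressly makes no
claim on stability or bit complexity. Integer multiplication has also been
improved \cite{OAI2}. However, the standard reduction of the Fourier transform
to multiplication packs the data into integers with $\Omega(N\log N)$ digits,
so even a linear-size multiplier would not give $o(N\log N)$ gates that way.
Precision is a real obstacle, since in Ailon's model every speedup of the FFT
forces ill-conditioned intermediate results \cite{Ailon}.

In this paper, we obtain a power saving in the number of \emph{gates}. Real and
imaginary parts are stored in two's complement notation with $\nin=w+s$ digits,
of which the upper $s\ge1$ are a sign extension. Norms are Euclidean.

\medskip
\noindent\textbf{Main result.} \emph{Fix $\eps>0$. For all sufficiently large
$n$, and for $1\le A\le\sqrt n$ and $4\le w\le 2n$, there is a circuit of NOT,
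CNOT and Toffoli gates on the $2N\nin$ data qubits, with no further qubits,
which has
\begin{equation}
n_g=O\Bigl(N\bigl[\nin+(\sqrt n+w/s)\,A\,n^{\eps}\bigr]\Bigr)
\label{main}
\end{equation}
gates and the following property. If the $x_j$ are Gaussian integers and
\begin{equation}
|x_j|\le2^{w-4},\qquad |X_k|\le 2^{w-4}\qquad(0\le j,k<N),
\label{range}
\end{equation}
it maps $\bigotimes_j\ket{x_j}$ to $\bigotimes_k\ket{\widetilde X_k}$, where
\begin{equation}
\|\widetilde X-X\|\le 2^{-A}\|x\|+C\sqrt N
\label{error}
\end{equation}
and $C$ is an absolute constant.}
\medskip

The last term of \eqref{error} is a root-mean-square rounding error of $O(1)$
units in the last digit. Condition \eqref{range} says that nothing overflows.
Two cases are of particular interest.
\begin{itemize}
\item[(a)] For $s=1$ and $w\le\sqrt n$, we have
$n_g=O(AN(\log N)^{1/2+\eps})$.
\item[(b)] In the format $\nin=m+n$ of \cite{ASY}, with $m\le n$, every input is
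admissible and $n_g=O(N\log N)$ for all $A\le n^{1/2-\eps}$. This order is
optimal once $m$ and $A$ exceed suitable constants.
\end{itemize}
To our knowledge, no circuit with $o(N\log N)$ gates has been published for the
Fourier transform at fixed accuracy, even among classical Boolean circuits.

Several ingredients come from earlier work. The reduction to primes just below
a power of two follows Harvey and van der Hoeven \cite{HvdH}. The two low-rank
matrices of Sect.~\ref{binary} are of Frankl--Wilson type \cite{FW}, and playing
two characteristics against each other is the idea behind \cite{OAI1,OAI2}.
Fast application of sparse matrices by a double commutator appears in
\cite[Sect.~15.2]{Depth}, which builds on a preprint cited there as [Alm26b].
We have seen only part of \cite{Depth} and claim no priority for
Sect.~\ref{binary}, where we prove the version we need. Using a polynomial on
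typical frequencies and a low-rank matrix on the others goes back to the
non-rigidity theorems \cite{AW,DL}. Lifting is taken from integer transforms
\cite{OCN,Li}. Our contribution is to carry out the whole complex Fourier
transform with short words (Sects.~\ref{toeplitz} and \ref{evolution}) and
inside the data register (Sect.~\ref{circuit}).

The paper is arranged as follows. Sect.~2 reduces the transform to a product of
small convolutions. Sect.~3 provides the arithmetic operations, and Sect.~4
combines them into a stable circuit for this product. In Sect.~5, we build the
QFFT, count its gates and prove the lower bound. Sect.~6 treats image filters,
and Sect.~7 discusses the limits of the result. Overflow and rounding in the
data register are analyzed in the Appendix.

\section{Elementary operations required for the QFFT}

From now on $n$ is large, $\log$ means $\log_2$, and $0<\eps<1/10$ is fixed.
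Implied constants may depend on $\eps$. We prove \eqref{main} with $5\eps$ in
place of $\eps$, which is equivalent.

\subsection{Algorithm of the QFFT}
\label{algorithm}

We shall need $F_{2^\nu}$ for $n/2\le\nu\le n$. Put $r=\lceil4\log n\rceil$ and
$Q=2^r$, and let $d$ be the largest integer with $2(rd-2)\le\nu$. By Huxley's
theorem \cite{Huxley}, the interval $(y-y^\theta,y]$ contains
$(1+o(1))y^\theta/\ln y$ primes for fixed $7/12<\theta<1$. Taking $\theta=2/3$,
we find distinct primes $p_1,\dots,p_d$ between $Q(1-1/(2n))$ and $Q$. Then
$M=p_1\cdots p_d$ and $N_1=Q^d/4$ satisfy
\begin{equation}
2N_1\le M\le Q^d\le4\sqrt N .
\end{equation}

First, write $2^\nu=N_1\cdot N_1\cdot2^{n_0}$, where $0\le n_0<2r$. The
Cooley--Tukey factorization expresses $F_{2^\nu}$, up to permutations and
diagonal phases, as three \emph{passes}. Two of them apply $F_{N_1}$ to
$2^\nu/N_1\ge N_1$ separate columns. The third applies $F_{2^{n_0}}$.

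Second, Bluestein's identity $2jk=j^2+k^2-(k-j)^2$ \cite{Bluestein} expresses
$F_{N_1}$, up to diagonal phases, as the upper left block of the $M\times M$
circulant with kernel $N_1^{-1/2}e^{\pi il^2/N_1}$ for $|l|<N_1$ and zero
elsewhere. This circulant equals $F_M^{-1}\Lambda F_M$ with $\Lambda$ diagonal,
and
\begin{equation}
\|\Lambda\|=O(1).
\label{Lambda}
\end{equation}
Indeed, van der Corput's inequality \cite[Theorem 2.2]{GK} bounds a sum of
$e^{2\pi i\phi(l)}$ over an interval of length $I$ by
$O(I\kappa^{1/2}+\kappa^{-1/2})$ if $\phi''=\kappa>0$. Here $\kappa=1/N_1$ and
$I\le2N_1$. Note also that $F_M^{-1}$ is $F_M$ followed by the index reversal
$k\mapsto-k$.

Third, $M$ is odd, so the same identity can be divided by 2 modulo $M$. Up to
diagonal phases, $F_M$ is therefore the circulant $K$ with kernel
$M^{-1/2}W_M^{-l^2(M+1)/2}$. Under the identification
$\Z_M\cong\prod_j\Z_{p_j}$, we have $K=\bigotimes_jK_j$, where $K_j$ is a
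circulant with kernel $p_j^{-1/2}W_{p_j}^{c_jl^2}$ and $c_j\not\equiv0$. Each
$K_j$ is unitary by the evaluation of quadratic Gauss sums. Taking logarithms
of its eigenvalues and subtracting their mean, we obtain
\begin{equation}
K=e^{i\varphi}e^{i\cH},\qquad \cH=\sum_{j=1}^d\cH_j .
\label{hamiltonian}
\end{equation}
Here $\cH_j$ is a Hermitian circulant acting on the $j$th tensor factor, which
we call a \emph{site}. Its eigenvalues $\lambda_j(\xi_j)$ have mean zero and lie
in an interval of length $2\pi$. At the frequency $\xi=(\xi_1,\dots,\xi_d)$, the
eigenvalue of $\cH$ is $\lambda(\xi)=\sum_j\lambda_j(\xi_j)$.

Thus it remains to apply $e^{i\cH}$ to many columns at once. Note that $\cH$ acts
on an array of numbers, not on quantum amplitudes.

\subsection{Elementary operations}

We call a matrix \emph{monomial} if each row and each column has at most one
nonzero entry. It may be rectangular. A \emph{program of length $\ell$} for a
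matrix $T$ is a sequence of arrays $z_0=x,z_1,\dots,z_\ell=Tx$, in which each
$z_i$ $(i\ge1)$ is
\begin{itemize}
\item the sum of two earlier arrays, or
\item an earlier array multiplied by a fixed monomial matrix with entries of
modulus at most 2.
\end{itemize}
In all our programs, the arrays are at most a constant factor longer than $x$.
Lengths add under products and, with one more step, under sums. A program for
$T$ is also a program for $T\otimes I$. Multiplication by constants of modulus
at most $2^k$ takes $k$ steps. The usual fast algorithms give length $O(k)$ for
the Walsh--Hadamard and Fourier transforms of size $2^k$.

\section{Circuits for arithmetic operations}

\subsection{Floating-point evaluation}
\label{float}

In the workspace, a real number is stored as $\pm u2^e$ with an integer
$0\le u<2^P$, where $\log n\le P\le n^{O(1)}$. Constants are rounded to multiples
of $2^{-P}$. All our computations start from integers of at most $2n$ digits
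and take $n^{O(1)}$ successive steps. Every computed number is therefore a
multiple of $2^{-n^{O(1)}}$ and has modulus at most $2^{n^{O(1)}}$. Exponents of
$O(\log n)$ bits thus exclude both overflow and underflow. An addition or
multiplication costs $P(\log n)^{O(1)}$ Boolean gates \cite{SS}.

Each step of a program commits an error of at most $\upsilon=O(2^{-P})\le1$
times the largest norm of its operands. Let $E_i$ be the largest error up to
step $i$. Since $\|z_i\|\le2^i\|x\|$, we have
$E_i\le3E_{i-1}+\upsilon2^{i-1}\|x\|$, and hence
\begin{equation}
E_\ell\le\upsilon\,3^\ell\|x\|.
\label{round}
\end{equation}
This remains true if some steps are other linear maps of norm at most 2,
evaluated with the same accuracy. We use \eqref{round} only for short programs
or small arrays.

Conversion from a $w$-digit integer costs $O(w+P\log n)$ gates. One locates the
leading digit by bisection, keeping a window of $2^j+P$ digits for decreasing
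$j$. The opposite conversion, truncated to an integer and reduced modulo $2^w$,
has the same cost if the small shifts are done first.

\subsection{Sums of convolutions on binary sites}
\label{binary}

Consider an array whose index consists of $d$ sites of $h$ bits each and at
least $dh$ further \emph{spectator} bits. Let $C_j$ be a convolution over the
group $\F_2^h$ of site $j$, with a kernel of $\ell_1$-norm at most 1. We show
that, for each fixed $\sigma>0$,
\begin{equation}
\sum_{j=1}^dC_j\quad\text{has a program of length }O(d^\sigma h).
\label{sum}
\end{equation}

Fix a power of two $q\ge\max(4,7/\sigma)$, and put $\rho=2^{q^3}$ and
$g=2^{2q^2}\le\rho$. Let $i,j$ range over the $\rho$ words of length $q^2$ on
$2^q$ letters, and let $\Delta$ be their Hamming distance. Define
\begin{equation}
\Gamma_{ij}=\sum_{l=0}^{q-1}\binom\Delta l\bmod2,\qquad
\Theta_{ij}=\prod_{l=1}^q\Bigl(1-\frac\Delta{lq}\Bigr).
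\end{equation}
By Lucas' theorem, $\Gamma_{ij}=1$ exactly when $q$ divides $\Delta$. Both
matrices are linear combinations of the matrices $\binom\Delta l$ with $l\le q$.
Each of these is a sum, over the sets of $l$ positions, of matrices with at most
$2^{ql}$ distinct rows. There are at most $2^{q^2}$ such sets in all, so
$\Gamma$ has rank at most $g$ over $\F_2$, and $\Theta$ has rank at most $g$ over
$\mathbb R$. Write $\Gamma_{ij}=u_i\cdot v_j$ with $u_i,v_j\in\F_2^g$, and
$\Theta_{ij}=\sum_{a=1}^g\alpha_{ia}\beta_{aj}$. Then $u_i\cdot v_i=1$,
$\Theta_{ii}=1$, and
\begin{equation}
i\ne j,\ \ \Theta_{ij}\ne0\quad\Longrightarrow\quad u_i\cdot v_j=u_j\cdot v_i=0.
\label{compatible}
\end{equation}

Suppose that $d>1$ is a power of $\rho$. Arrange the sites in $\rho$ rows. Let
$b_i\in U=(\F_2^h)^{d/\rho}$ be the index of row $i$, and let $C^{(i)}$ be the
sum of the convolutions in that row. From the spectator bits, take an index
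$\eta=(\eta_1,\dots,\eta_g)\in U^g$, and write
$v_i\cdot\eta=\sum_av_{ia}\eta_a\in U$. Let $S_i$ be the permutation matrix of
\begin{equation}
(b_i,\eta)\longmapsto
\bigl(v_i\cdot\eta,\ \eta+u_i\otimes(b_i+v_i\cdot\eta)\bigr).
\end{equation}
It exchanges $b_i$ with $v_i\cdot\eta$, and $S_i^2=I$. Let $Y_i$ be obtained from
$C^{(i)}$ by replacing each translation $b_i\mapsto b_i+y$ with
$\eta\mapsto\eta+u_i\otimes y$. Substitution gives $S_iY_iS_i=C^{(i)}$.

If $i\ne j$ and $\Theta_{ij}\ne0$, then $S_j$ commutes with $S_i$ and $Y_i$, since
by \eqref{compatible} neither side changes what the other reads. Therefore
\begin{equation}
\sum_{j,k}\Theta_{ij}\Theta_{ik}[S_k,[S_j,Y_i]]=[S_i,[S_i,Y_i]]=2Y_i-2C^{(i)}.
\end{equation}
Summing over $i$, we get
\begin{equation}
\sum_iC^{(i)}=\sum_iY_i-\frac12\sum_{a,a'=1}^g
\Bigl[\sum_k\beta_{a'k}S_k,\Bigl[\sum_j\beta_{aj}S_j,\
\sum_i\alpha_{ia}\alpha_{ia'}Y_i\Bigr]\Bigr].
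\label{commutator}
\end{equation}
The right-hand side needs $O(1)$ steps and $4g^2+1$ applications of linear
combinations of the $Y_i$.

Group the sites of $\eta_1,\dots,\eta_g$ that have the same position into one
new site of $gh$ bits. Each linear combination of the $Y_i$ is then a sum of
convolutions on $d/\rho$ new sites, with kernels of $\ell_1$-norm $O(1)$. After a
rescaling, it is an instance of the same problem, and the original $dh$ bits
serve as its spectators. The length $\Sigma(d,h)$ thus obeys
\begin{equation}
\Sigma(d,h)\le(4g^2+1)\,\Sigma(d/\rho,gh)+O(1).
\end{equation}
Two Walsh--Hadamard transforms give $\Sigma(1,h)=O(h)$. Since
$5g^3\le\rho^{7/q}\le\rho^\sigma$, we obtain \eqref{sum} for powers of $\rho$.
For general $d$, split the sites according to the base-$\rho$ expansion of $d$
and add up the resulting geometric series.

\subsection{Sums of Toeplitz matrices}
\label{toeplitz}

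Now let the array have $d$ sites of size $Q=2^r$. Call a family $(Y_j)$ of
$Q\times Q$ matrices \emph{cheap} if the sum $\mathbf Y=\sum_jY_j$, with $Y_j$
acting on site $j$, has a program of length $O((dQ)^\sigma)$, where
$0<\sigma<1$ is fixed. Each of the following rules will be used $O(1)$ times.

(i) Diagonal families with entries $O(Q)$ are cheap, because $\mathbf Y$ is
diagonal with entries $O(dQ)$.

(ii) Conjugation by unitary monomial matrices preserves cheapness, because their
tensor product is monomial.

(iii) Let $G$ have norm at most 3 and act on $k\le\lceil r\sigma/4\rceil$ bits of
a site. Then the constant family $(G)$ is cheap. To see this, expand $G$ in
$4^k=O(Q^\sigma)$ Pauli strings, with coefficients of modulus at most 3. A
diagonal string costs $O(\log d)$ steps. Any other string is conjugate, by a
unitary monomial matrix, to the flip of the first bit of the site. The sum of
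these flips costs $O(d^\sigma)$ steps by \eqref{sum} with $h=1$, the second bits
of the sites being the spectators.

(iv) For such $k$, conjugation by $F=F_{2^k}\otimes I$ preserves cheapness. Since
$F^4=I$, we have $F=e^{i\pi G/2}$ with a Hermitian $G$ as in (iii), whose
eigenvalues lie in $\{0,1,2,3\}$. The map ${\rm ad}_G=[G,\,\cdot\,]$ is
diagonalizable with eigenvalues in $\{-3,\dots,3\}$. Let $\psi$ be the polynomial
of degree at most 6 that interpolates $e^{i\pi z/2}$ at these points. Then
$FYF^{-1}=\psi({\rm ad}_G)Y$. Different sites commute, so
\begin{equation}
\sum_jFY_jF^{-1}=\psi({\rm ad}_{\mathbf G})\mathbf Y,
\end{equation}
and the right-hand side uses $\mathbf G$ and $\mathbf Y$ a bounded number of times.

By the Cooley--Tukey factorization, $F_Q$ is a product of unitary monomial
matrices and at most $\lceil4/\sigma\rceil$ factors of the type in (iv). Hence
every family of circulants with entries $O(1)$ is cheap. A Toeplitz matrix with
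diagonals $t_l$ is the sum of a circulant and a skew-circulant, with kernels
$(t_l\pm t_{l-Q})/2$ for $0<l<Q$ and with $t_0$ assigned to the circulant.
Conjugation by ${\rm diag}(e^{\pi il/Q})$ turns the skew-circulant into a
circulant. So Toeplitz families with entries $O(1)$ are cheap as well.

Finally, $\cH_j$ in \eqref{hamiltonian} is the upper left block of a $Q\times Q$
Toeplitz matrix with entries of modulus at most $2\pi$. We can therefore apply
$\cH$ by padding the $M$ entries with zeros to $Q^d\le2M$ entries, applying a
cheap sum, and restricting again. Since $dQ\le2n^5$, the choice $\sigma=\eps/5$
shows that
\begin{equation}
\cH\quad\text{has a program of length }O(n^\eps).
\label{cheapH}
\end{equation}

\section{Decomposition of the convolution}
\label{evolution}

Most eigenvalues of $\cH$ are $O(\sqrt n)$, and on these a polynomial of degree
$O(\sqrt n)$ approximates $e^{i\lambda}$. On the remaining eigenvalues, however,
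the polynomial is huge, and it would amplify the rounding errors. We therefore
divide the evolution into short time steps and correct each of them, so that
every step is close to a unitary matrix in operator norm.

\subsection{Exceptional frequencies}

We treat $t$ columns together, where $t$ is the power of two with
$n^{10}\le t<2n^{10}$. Conjugating column $a$ by multiplication with a character
shifts its eigenvalues to $\lambda(\xi+\chi_a)$, for any prescribed frequency
$\chi_a$. Let $\widehat\cH$ be the direct sum of these $t$ conjugates of $\cH$.
It also satisfies \eqref{cheapH}, and it suffices to apply $e^{i\widehat\cH}$. Put
\begin{equation}
L=\pi\sqrt{2d\ln(4t)}=O(\sqrt n),\qquad
E(\xi)=\{a:\ |\lambda(\xi+\chi_a)|>L\}.
\end{equation}
We can choose the $\chi_a$ so that
\begin{equation}
|E(\xi)|\le n\quad\text{for every }\xi .
\label{few}
\end{equation}
Indeed, for independent uniform $\chi_a$, Hoeffding's inequality
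\cite{Hoeffding} gives $\Pr[a\in E(\xi)]\le2e^{-L^2/(2\pi^2d)}=1/(2t)$. Hence
$\Pr[|E(\xi)|\ge n]\le\binom tn(2t)^{-n}\le2^{-n}$, and there are only $M<2^n$
frequencies.

Next, let $\Phi$ consist of $\mu=n^3$ distinct rows of the $t\times t$
Walsh--Hadamard matrix, scaled so that its columns are unit vectors. It has a
program of length $O(\log n)$, and $\|\Phi\|=\sqrt{t/\mu}$. We choose the rows so
that any two distinct columns have an inner product of modulus at most $1/(2n)$.
These inner products are the averages of the $t-1$ nontrivial characters over
the chosen rows. By Hoeffding's inequality for sampling without replacement, a
random choice fails with probability at most $2te^{-n/8}<1$.

Let $\Phi_E$ be the submatrix with columns in $E=E(\xi)$. By \eqref{few},
$\|\Phi_E^*\Phi_E-I\|\le1/2$. Thus the left inverse
$\Phi_E^+=(\Phi_E^*\Phi_E)^{-1}\Phi_E^*$ has norm at most $\sqrt2$.

\subsection{One time step}

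Set $D=A+\lceil12\log n\rceil$ and $J=\lceil2{\rm e}L/D\rceil$, so that
$JD=O(\sqrt n)$. Define
\begin{equation}
f(\lambda)=\sum_{k=0}^{D-1}\frac{(i\lambda/J)^k}{k!},\qquad
\varrho(\lambda)=e^{i\lambda/J}-f(\lambda),\qquad
p(\lambda)=\Bigl(\frac\lambda{2L}\Bigr)^D .
\end{equation}
Taylor's theorem and $D!\ge(D/{\rm e})^D$ give
\begin{equation}
|\varrho(\lambda)|\le\frac{|\lambda/J|^D}{D!}\le|p(\lambda)|
\qquad\text{for all real }\lambda .
\label{taylor}
\end{equation}

Fix $\xi$, and regard $p$ and $\varrho$ as $t\times t$ diagonal matrices,
evaluated at the numbers $\lambda(\xi+\chi_a)$. Subscripts $E$ and $\bar E$ denote
restrictions to $E$ and to its complement. By \eqref{taylor} and the definition
of $E$,
\begin{equation}
\|\varrho_{\bar E}\|\le\|p_{\bar E}\|\le2^{-D},\qquad
\|\varrho_Ep_E^{-1}\|\le1,\qquad \|\varrho_Ep_E^{-2}\|\le2^D .
\label{bounds}
\end{equation}
Define the $\mu\times\mu$ matrix
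\begin{equation}
B_\xi=(\Phi_E^+)^*\,\varrho_Ep_E^{-2}\,\Phi_E^+,\qquad \|B_\xi\|\le2^{D+1},
\end{equation}
with $B_\xi=0$ if $E$ is empty. With $V=\Phi_E^+\Phi_{\bar E}$, we have
$\|V\|\le\sqrt t$ and
\begin{equation}
p\,\Phi^*B_\xi\Phi\,p=
\begin{pmatrix}
\varrho_E&\varrho_Ep_E^{-1}Vp_{\bar E}\\[1mm]
p_{\bar E}V^*\varrho_Ep_E^{-1}&p_{\bar E}V^*\varrho_Ep_E^{-2}Vp_{\bar E}
\end{pmatrix}.
\end{equation}
The upper left block reproduces the Taylor remainder exactly where it may be
large. By \eqref{bounds}, the whole matrix differs from $\varrho$ by at most
$(2\sqrt t+t+1)2^{-D}\le4t2^{-D}$ in norm.

Let $\cB$ act on $\mu$ columns by applying $F_M$ to each column, multiplying by
$B_\xi$ at each frequency, and applying $F_M^{-1}$. The matrix $\Phi$ acts on the
column label and so commutes with $F_M$. Consequently,
\begin{equation}
T=f(\widehat\cH)+p(\widehat\cH)\,\Phi^*\cB\,\Phi\,p(\widehat\cH)
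\quad\text{satisfies}\quad
\bigl\|T-e^{i\widehat\cH/J}\bigr\|\le4t2^{-D}.
\label{step}
\end{equation}

\subsection{Boolean circuit for the Fourier transform}
\label{boolean}

Regard $2^{-D}\cB$, whose norm is at most 2, as a single step. By \eqref{cheapH}
and Horner's rule, $T$ then has a program of length $O(Dn^\eps)$. By
\eqref{round}, a mantissa of
\begin{equation}
P=\Theta(Dn^\eps)=O(An^{2\eps})
\end{equation}
bits evaluates $T$ with an error of at most $2^{-D}$ times the norm of its input.

The special step acts on only $\mu M$ entries, so we can afford a crude method.
Bluestein's identity and the radix-2 FFT give a program of length $O(n)$ for
$F_M$. The matrices $2^{-D}B_\xi$ take $O(\mu)$ steps, with one monomial matrix
for each cyclic diagonal. Mantissas of $O(n^3)$ bits therefore achieve the
accuracy $2^{-P}$. The cost is $Mn^9(\log n)^{O(1)}=O(tM)$ gates, which is no more
than that of an ordinary step.

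We now repeat $T$ a total of $J$ times. Each computed time step differs from the
unitary $e^{i\widehat\cH/J}$ by a relative error of at most $5t2^{-D}$. Thus the
total relative error is at most
\begin{equation}
(1+5t2^{-D})^J-1\le10Jt2^{-D}\le\delta,\qquad \delta:=2^{-A}/n .
\end{equation}
In particular, $P$ need not grow in proportion to the total number of steps.
The number of gates per entry is
\begin{equation}
J\cdot O(Dn^\eps)\cdot P(\log n)^{O(1)}=O(An^{1/2+4\eps}).
\end{equation}

In Sect.~\ref{algorithm}, the number of columns is a multiple of $t$. All the
remaining factors are monomial with bounded entries, by \eqref{Lambda}, except
for $F_{2^{n_0}}$, which has a program of length $O(\log n)$. We have thus obtained
a Boolean circuit that, for \emph{every} input $z$, returns a floating-point
array $y$ with
\begin{equation}
\|y-F_{2^\nu}z\|=O(\delta)\|z\|,\qquad
\text{using }O\bigl(2^\nu An^{1/2+4\eps}\bigr)\text{ gates}.
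\label{classical}
\end{equation}
Each of its three passes consists of independent \emph{blocks}, and each block
has at most $\sqrt N\,n^{O(1)}$ gates.

\section{Quantum circuit and computational complexities}
\label{circuit}

\subsection{Decomposition into lifting steps}
\label{lifting}

We first clear the upper $s$ digits of each word by CNOT gates controlled by the
sign digit. This provides $2Ns$ clean qubits. All further work is done on
$w$-digit words modulo $2^w$, and at the end the sign extension is restored.

A \emph{lifting step} adds a function of some of the words to the other words.
It is a permutation of basis states, however the function is rounded. Let $u$
and $v$ be the even and odd parts of $x$, and let $F=F_{N/2}$. The three lifting
steps \cite{Li}
\begin{equation}
v\leftarrow v+Fu,\qquad u\leftarrow u-F^{-1}v,\qquad v\leftarrow v+Fu
\label{lift}
\end{equation}
map $(u,v)$ to $(-F^{-1}v,Fu)$. A negation and a permutation of the words then give
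$(Fu,Fv)$. It remains to form
\begin{equation}
X_k=\frac{(Fu)_k+W_N^k(Fv)_k}{\sqrt2},\qquad
X_{k+N/2}=\frac{(Fu)_k-W_N^k(Fv)_k}{\sqrt2}.
\label{butterfly}
\end{equation}
Up to negations and exchanges, multiplication by $W_N^k$ and the butterfly are
plane rotations by angles $|\theta|\le\pi/2$. As in \cite{OCN,ASY}, each is a
product of three lifting steps,
\begin{equation}
\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}=
\begin{pmatrix}1&-\tan\frac\theta2\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ \sin\theta&1\end{pmatrix}
\begin{pmatrix}1&-\tan\frac\theta2\\0&1\end{pmatrix}.
\label{shear}
\end{equation}
In each of these nine lifting steps, the increment is computed in floating point
with relative error $O(\delta)$ and truncated to integers. The Appendix shows that
this yields \eqref{error}.

\subsection{Workspace and total number of quantum gates}

We use two standard facts. A Boolean circuit with $S$ gates can write its result
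into a fresh register by $O(S)$ reversible gates, using $O(S)$ clean qubits that
are returned to zero \cite{Bennett}. Addition modulo $2^w$ takes $O(w)$ gates
\cite{Cuccaro}. The steps \eqref{shear} are performed word by word, with
$N(O(w)+P(\log n)^{O(1)})$ gates in total.

For \eqref{lift}, a whole floating-point array may not fit into the clean
qubits. We therefore compute $Fu$ in $R$ portions, where $R$ is a power of two.
Put $2^\nu=N/(2R)$. For $0\le a<R$,
\begin{equation}
(Fu)_{a+Rk}=\bigl(F_{2^\nu}z^{(a)}\bigr)_k,\qquad
z^{(a)}_j=\frac1{\sqrt R}\sum_{l=0}^{R-1}W_{N/2}^{a(j+2^\nu l)}\,u_{j+2^\nu l}.
\label{fold}
\end{equation}
For each $a$ in turn, we compute $z^{(a)}$ entry by entry and then the three
passes of \eqref{classical} block by block, writing into fresh arrays. We add the
truncated result to the corresponding words of $v$ and undo the computation of
the arrays.

The four arrays occupy $O(NP/R)$ qubits. This is at most $Ns$ for a suitable
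$R=O(1+P/s)$, and then $R\le n$ and $\nu\ge n/2$. The other $Ns$ clean qubits
suffice for the $\sqrt N\,n^{O(1)}$ intermediate bits of one block. The rounding
errors in all the $z^{(a)}$ together are $O(R^{3/2}2^{-P})\|u\|$, and
$\sum_a\|z^{(a)}\|^2=\|u\|^2$. So the increment has relative error $O(\delta)$, as
required. The step with $F^{-1}$ differs only by an index reversal and a sign.

The sums in \eqref{fold} cost $RN(O(w)+P(\log n)^{O(1)})$ gates, and the $R$
transforms cost $O(NAn^{1/2+4\eps})$. The sign extensions and the permutations of
words cost $O(N\nin)$. Since $P=O(An^{2\eps})$ and $A\le\sqrt n$, the total is
\begin{equation}
n_g=O\Bigl(N\bigl[\nin+(\sqrt n+w/s)\,A\,n^{5\eps}\bigr]\Bigr).
\end{equation}
Every qubit ends as a digit of the output, so there is no garbage. This proves
the main result.

Case (a) is immediate. Its range condition is mild for noise-like data: if the
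$x_j$ are independent $m$-digit numbers of mean zero, Hoeffding's inequality
shows that \eqref{range} holds with high probability for $w=m+O(\log n)$.

For case (b), let all real and imaginary parts have modulus at most $2^m$. Then
$|X_k|\le2^{m+(n+1)/2}$, so \eqref{range} always holds with
$w=m+\lceil n/2\rceil+5$ and $s=\lfloor n/2\rfloor-5$. Hence
$n_g=O(N(n+An^{1/2+\eps}))$. Table~\ref{costs} compares the results.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|}\hline
Circuit & Word length & Number of gates\\ \hline
Ref.~\cite{ASY} & $m+\log N$ & $O(N\log^2N)$\\
Radix-2 FFT in place of \eqref{classical} & either &
$N\log N(\log\log N)^{O(1)}$\\
This work, case (b) & $m+\log N$ & $\Theta(N\log N)$\\
This work, case (a) & $w+1$ & $O(N(\log N)^{1/2+\eps})$\\ \hline
\end{tabular}
\caption{Gate counts for a fixed accuracy and a fixed number $m$ or $w$ of data
digits. Words of length $w+1$ require the condition \eqref{range}.}
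\label{costs}
\end{table}

\subsection{Lower bound for words of $m+\log N$ digits}

Let $A\ge7$ and $2^{m-7}\ge C+1$. Consider any in-place circuit of NOT, CNOT and
Toffoli gates, with any number of ancillas, that satisfies \eqref{error} on all
$m$-digit inputs. Put $c_j=e^{\pi ij^2/N}$. Every entry of $F_Nc$ has modulus 1.
Let $x^\pm$ be the nearest Gaussian integer arrays to $2^{m-2}(2+2i\pm c_j)$.
Their real and imaginary parts lie in $[0,2^m)$, so the upper $n$ digits of every
word are 0. Moreover, $\|x^\pm\|\le2^m\sqrt N$.

On the coefficients $k\ne0$, the output is within
$(1+C+2^{m-A})\sqrt N\le2^{m-6}\sqrt N$ of $\pm2^{m-2}F_Nc$ in norm. Thus at most
$N/64$ of them deviate by more than $2^{m-3}$. For each $k\ne0$ and one of the two
signs, the real or the imaginary part of $\pm2^{m-2}(F_Nc)_k$ lies in
$[-2^{m-2},-2^{m-2}/\sqrt2]$. For one of the two inputs, therefore, at least
$(N-1)/2-N/64\ge N/4$ output words lie in $[-2^m,0)$. The upper $n$ digits of these
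words are 1. A gate flips at most one qubit, so
\begin{equation}
n_g\ge\tfrac14N\log N .
\end{equation}
In this format, the transform thus costs no more, up to a constant factor, than
writing down its signs.

\section{Filtering based on the QFFT}

The condition \eqref{range} is needed only because the output is stored in fixed
point. Consider square images with $N$ pixels of $m\le\sqrt n$ digits, and a
frequency filter whose multipliers have modulus at most 1. Apply
\eqref{classical} with $\nu=n/2$ to the rows and columns, multiply by the filter,
and transform back. By \cite{Bennett}, this gives a circuit
\begin{equation}
\sum_\alpha c_\alpha\ket{x^{(\alpha)}}\ket0\longmapsto
\sum_\alpha c_\alpha\ket{x^{(\alpha)}}\ket{y^{(\alpha)}}
\end{equation}
with $O(AN(\log N)^{1/2+\eps})$ gates and at most as many ancillas, all returned
to zero. Here $y^{(\alpha)}$ is the filtered image in floating point, with an error
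of at most $2^{-A}\|x^{(\alpha)}\|$. This version is not in place, but it applies
to all images, including those with large spectral peaks.

\section{Summary and Discussion}

We have given a garbage-free QFFT with $O(N(\log N)^{1/2+\eps})$ gates and one
spare qubit per word at fixed word length and accuracy. For the longer words of
\cite{ASY}, we have determined the optimal order $N\log N$. The saving survives
rounding because ill-conditioning is confined to the inside of each short time
step \eqref{step}. This is consistent with the tradeoffs of \cite{Ailon}.

The result is asymptotic. Its constants are very large, and it gives no advantage
at practical sizes. As in \cite{ASY}, gates may act on arbitrary qubits and the
constants are precomputed. The circuit is deterministic, but the $\chi_a$ and the
rows of $\Phi$ were shown to exist by a probabilistic argument. The bound
\eqref{error} controls the root-mean-square error and not each coefficient
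separately, and we have treated only $A\le\sqrt{\log N}$. We do not know whether
the exponent $1/2$ in case (a) can be lowered.

\appendix
\section{Overflow and rounding in the lifting steps}

First consider Sect.~\ref{lifting} in exact arithmetic, and put $b=2^{w-4}$. By
\eqref{range} and \eqref{butterfly}, the entries of $Fu$ and $Fv$ have modulus at
most $\sqrt2\,b$. The entries occurring in \eqref{lift} are thus at most
$(1+\sqrt2)b$. Each rotation acts on a pair of norm at most $\sqrt2\,b$, so the
intermediate values in \eqref{shear} are at most $2b$. Hence every exact real word
$y$ satisfies $|y|\le2^{w-2}$. Each exact intermediate array is at most one lifting
step away from an array of norm $\|x\|$, so its norm is at most $2\|x\|$.

A computed word may nevertheless wrap around. Let $\tilde y$ be its integer value
before the reduction modulo $2^w$, and let $\tilde y'\in[-2^{w-1},2^{w-1})$ be the
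value afterwards. If $\tilde y'\ne\tilde y$, then $|\tilde y-y|\ge2^{w-2}$, whereas
$|\tilde y'-y|\le3\cdot2^{w-2}$. In all cases, therefore,
\begin{equation}
|\tilde y'-y|\le3|\tilde y-y| .
\end{equation}

Let $\mathcal E$ and $\mathcal E'$ be the norms of the error before and after a
lifting step. The exact increment is a linear map of norm at most 1, and the
truncation changes each of at most $2N$ words by less than 1. Thus
\begin{equation}
\mathcal E'\le3\bigl(2\mathcal E+O(\delta)(2\|x\|+\mathcal E)+\sqrt{2N}\bigr).
\end{equation}
A negation multiplies the error by at most 3, and a permutation leaves it
unchanged. We start with $\mathcal E=0$ and perform nine lifting steps and two
negations. The final error is therefore at most $O(\delta)\|x\|+C\sqrt N$ with an
absolute constant $C$. Since $\delta=2^{-A}/n$, this is \eqref{error} for large $n$.

\begin{thebibliography}{99}
\bibitem{Shor} P.~W. Shor, SIAM J. Comput. \textbf{26}, 1484 (1997).
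\bibitem{ASY} R. Asaka, K. Sakai and R. Yahagi, Quantum circuit for the fast
Fourier transform, arXiv:1911.03055.
\bibitem{CT} J.~W. Cooley and J.~W. Tukey, Math. Comp. \textbf{19}, 297 (1965).
\bibitem{OAI1} OpenAI, An explicit power saving for the exact discrete Fourier
transform, preprint, github.com/openai/math (2026).
\bibitem{YL} Z. Yao and S. Liu, A numerical refinement of an exact discrete
Fourier transform bound, arXiv:2611.01257.
\bibitem{Depth} Depth-size tradeoffs for the Walsh--Hadamard transform,
arXiv:2612.27217.
\bibitem{OAI2} OpenAI, Integer multiplication below $n\log n$, preprint,
github.com/openai/math (2026).
\bibitem{Ailon} N. Ailon, An $n\log n$ lower bound for Fourier transform
computation in the well conditioned model, arXiv:1403.1307; Tighter Fourier
transform complexity tradeoffs, arXiv:1404.1741.
\bibitem{HvdH} D. Harvey and J. van der Hoeven, Ann. of Math. \textbf{193}, 563
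(2021).
\bibitem{FW} P. Frankl and R.~M. Wilson, Combinatorica \textbf{1}, 357 (1981).
\bibitem{AW} J. Alman and R. Williams, Probabilistic rank and matrix rigidity,
Proc. STOC (2017).
\bibitem{DL} Z. Dvir and A. Liu, Fourier and circulant matrices are not rigid,
Proc. CCC (2019).
\bibitem{OCN} S. Oraintara, Y.-J. Chen and T.~Q. Nguyen, IEEE Trans. Signal
Process. \textbf{50}, 607 (2002).
\bibitem{Li} J. Li, Reversible FFT and MDCT via matrix lifting, Proc. ICASSP (2004).
\bibitem{Huxley} M.~N. Huxley, Invent. Math. \textbf{15}, 164 (1972).
\bibitem{Bluestein} L.~I. Bluestein, IEEE Trans. Audio Electroacoust.
\textbf{18}, 451 (1970).
\bibitem{GK} S.~W. Graham and G. Kolesnik, \emph{Van der Corput's Method of
Exponential Sums} (Cambridge University Press, 1991).
\bibitem{SS} A. Sch\"onhage and V. Strassen, Computing \textbf{7}, 281 (1971).
\bibitem{Hoeffding} W. Hoeffding, J. Amer. Statist. Assoc. \textbf{58}, 13 (1963).
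\bibitem{Bennett} C.~H. Bennett, IBM J. Res. Dev. \textbf{17}, 525 (1973).
\bibitem{Cuccaro} S.~A. Cuccaro, T.~G. Draper, S.~A. Kutin and D.~P. Moulton, A new
quantum ripple-carry addition circuit, arXiv:quant-ph/0410184.
\end{thebibliography}

\end{document}
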